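\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\vol}{{\rm vol}}

\title[Minimal Lagrangians in branched covers]{Every Lagrangian is virtually minimal: mean curvature flow in K\"ahler-Einstein branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed Lagrangian submanifold of a polarized projective manifold is a smooth limit of projections of embedded minimal Lagrangians in K\"ahler-Einstein double covers. These are produced by the mean curvature flow of a totally real lift. In the orientable case, one further double cover makes them calibrated. We also prove that every embedded minimal Lagrangian in a compact negative K\"ahler-Einstein manifold is the unique volume minimizer in its homotopy class in the complement of a suitable divisor.
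\end{abstract}

\maketitle

\section{Introduction}

This paper gives a general construction of minimal, and in fact volume minimizing, Lagrangians in K\"ahler-Einstein manifolds. Throughout, a compact complex manifold with ample canonical bundle carries its Aubin-Yau metric, normalized by ${\rm Ric}=-g$. Let $Y$ be a projective manifold of complex dimension $n$. By a Hodge form we mean a K\"ahler form whose class is a real multiple of a rational class.

\begin{defn}
A Hodge Lagrangian is a closed, connected, embedded submanifold $L\subset Y$ of real dimension $n$ on which some Hodge form vanishes.
\end{defn}

By work of Duval-Sibony \cite{DS} and Guedj \cite{Gue}, these are the rationally convex totally real submanifolds of maximal dimension. Every closed connected Lagrangian in $\mathbb{CP}^n$ is an example. Nothing is assumed about the topology, Maslov class or curvature of $L$, and $Y$ need not have a real structure.

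Let $P$ be an ample line bundle and let $s\in H^0(Y,P^{2k})$ have smooth divisor $D$. The double cover branched along $D$ is $X=\{w\in P^k: w^2=s\}$. Its canonical bundle is the pullback of $K_Y\otimes P^k$, and so is ample for large $k$.

\begin{thm}\label{thm: main}
Let $L\subset Y$ be a real analytic Hodge Lagrangian. There are an ample line bundle $P$, a neighborhood $W$ of $L$, and for every large $k$ a smooth divisor $D_k\in|P^{2k}|$ disjoint from $W$, with the following properties. The double cover $\pi_k:X_k\to Y$ branched along $D_k$ is trivial over $W$, and for the K\"ahler-Einstein metric of $X_k$:
\begin{itemize}
\item[(i)] the mean curvature flow of either lift of $L$ exists for all time and converges exponentially to an embedded minimal Lagrangian $L_k$;
\item[(ii)] as $k\to\infty$, $\pi_k(L_k)\to L$ in $C^\infty$ and the second fundamental form of $L_k$ tends uniformly to zero.
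\end{itemize}
\end{thm}

\begin{thm}\label{thm: calibrated}
Suppose in addition that $L$ is orientable. Then there are a smooth branched double cover $Y_0\to Y$ and a lift $L_0$ of $L$ such that Theorem~\ref{thm: main} holds for $(Y_0,L_0)$ with every $L_k$ calibrated in $X_k$. In particular $L_k$ minimizes volume in its homology class, and hence in its Hamiltonian isotopy class.
\end{thm}

\begin{rk}
We make four comments on these statements.
\begin{itemize}
\item Real analytic Hodge Lagrangians are $C^\infty$ dense among all Hodge Lagrangians, by Lemma~\ref{lem: frame}. So every Hodge Lagrangian is a smooth limit of projections of minimal Lagrangians. This applies, for instance, to all of Vianna's exotic tori in $\mathbb{CP}^2$ \cite{Via}.
\item The Hodge condition is necessary for the projections. Suppose a Lagrangian in a K\"ahler-Einstein double cover avoids the ramification locus and projects diffeomorphically to $L$. The K\"ahler form descends to a strictly positive current with continuous potentials, smooth off $D$. Richberg regularization near $D$ turns it into a Hodge form vanishing on $L$.
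\item For fixed $k$, all smooth members of $|P^{2k}|$ give deformation equivalent covers. Thus the theorem finds a complex structure, within one family, for which the lift of $L$ has a nearby minimal representative.
\item Volume minimization is not automatic. In Remark~\ref{rk: example} we exhibit an embedded minimal Lagrangian torus that is null-homotopic.
\end{itemize}
\end{rk}

The same tools give a global result in a fixed K\"ahler-Einstein manifold. We write $d_L$ for the distance to $L$.

\begin{thm}\label{thm: divisor}
Let $(X,\omega)$ be a compact K\"ahler-Einstein manifold with ${\rm Ric}=-g$, and let $L\subset X$ be a closed, connected, embedded minimal Lagrangian. For every large $k$ there are a smooth divisor $D\in|K_X^{2k}|$ disjoint from $L$ and $c>0$ such that
$$
\Vol(F)-\Vol(L)\geq c\int_L\left(d_L(F)^2+|F^*\omega|^2\right)\vol_F
$$
for every immersion $F:L\to X\setminus D$ that is homotopic in $X\setminus D$ to the inclusion. In particular $\Vol(F)=\Vol(L)$ only if $F$ is a reparametrization of $L$.
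\end{thm}

Our starting point is the work of Collins-Jacob-Lin \cite{CJL}, which extends a theorem of H. Li \cite{Li}. They prove that the mean curvature flow takes an almost minimal, almost Lagrangian, totally real submanifold to a minimal Lagrangian. They propose using this to build new minimal Lagrangians in situations where the Lagrangian condition is hard to impose. The difficulty is to find initial data, since the K\"ahler-Einstein metric is not explicit. Theorem~\ref{thm: main} obtains such data from an arbitrary Hodge Lagrangian. The totally real setting is needed here, because the lift of $L$ has no reason to be Lagrangian for the Einstein metric.

The standard examples of minimal Lagrangians with negative Einstein constant are real loci and their small deformations; see Lotay-Pacini \cite{LP}. In products of hyperbolic surfaces there is a richer theory, due to Y.-I. Lee \cite{Lee} and recently Lowe-Marques-Neves \cite{LMN}. We know of no earlier construction that approximates a prescribed Lagrangian.

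On the side of minimization, Oh \cite{Oh} proved strict stability, and Goldstein \cite{Gol} found a calibration in a neighborhood of $L$. Goldstein also introduced the idea of calibrating by roots of pluricanonical forms. He used it to show that a real locus is homotopically minimizing outside a divisor, for a sequence of conformal approximations to the given metric. Theorem~\ref{thm: divisor} carries this out for every embedded minimal Lagrangian, and for the Einstein metric itself.

Two natural questions are not settled here. We do not construct minimal Lagrangians in a K\"ahler-Einstein manifold that is prescribed in advance. We also do not know whether every embedded minimal Lagrangian minimizes volume under Hamiltonian isotopies that cross the divisor of Theorem~\ref{thm: divisor}.

The main idea is to use the branch divisor as a wall. A real analytic totally real $L$ is fixed by an antiholomorphic involution of a small tube $W$. It is therefore totally geodesic for the complete K\"ahler-Einstein metric of $W$, constructed by Cheng-Yau \cite{CY1}. We choose $D_k$ to miss $W$ while forcing the Einstein volume form of $X_k$ to be very large everywhere else. The maximum principle then shows that the metrics of $X_k$ converge on $W$ to the Cheng-Yau metric, although the involution does not extend to $X_k$.

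Divisors avoiding a Lagrangian are produced by the $\bar\partial$ method of \cite{DS,Gue}; see \cite{AGM} for the symplectic version and \cite{BGS} for tubes. K\"ahler-Einstein metrics on branched covers are compared with a different local model in \cite{GH}.

Section~\ref{sec: background} collects the background. Section~\ref{sec: lower} constructs the divisors, and Section~\ref{sec: convergence} proves Theorem~\ref{thm: main}. Section~\ref{sec: thin} studies thin tubes and proves Theorem~\ref{thm: calibrated}. Theorem~\ref{thm: divisor} is proved in Section~\ref{sec: fixed}.

\section{Background}\label{sec: background}

\subsection{Volume forms}
For a smooth volume form $\nu=e^u\prod_j i\,dz_j\wedge d\bar z_j$, set $\kappa(\nu)=\ddb u$. Suppose that $\kappa(\nu)>0$. We call $\nu$ a \emph{subsolution} if $\kappa(\nu)^n/n!\geq\nu$, and a \emph{supersolution} if $\kappa(\nu)^n/n!\leq\nu$. Equality says that $\det(u_{j\bar l})=e^u$, that is, $\kappa(\nu)$ is K\"ahler-Einstein with ${\rm Ric}=-g$ and volume form $\nu$. Since $\log\det$ is concave, a weighted geometric mean of subsolutions is a subsolution.

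\begin{lem}\label{lem: comparison}
Let $F:M\to N$ be a holomorphic map of $n$-dimensional complex manifolds. Let $\nu$ be a supersolution on $M$ and $\beta$ a subsolution on $N$. If $F^*\beta\leq\nu$ on the boundary, possibly empty, of a compact set $Q\subset M$, then $F^*\beta\leq\nu$ on $Q$.
\end{lem}
\begin{proof}
Otherwise $F^*\beta/\nu$ has an interior maximum greater than $1$. Near that point $F$ is a local biholomorphism, and at that point $F^*\kappa(\beta)\leq\kappa(\nu)$. Taking $n$-th powers gives $F^*\beta\leq\nu$ there, a contradiction.
\end{proof}

We need two results on the Monge-Amp\`ere equation. The first is Savin's small perturbation theorem \cite{Sav} followed by the Schauder estimates. It was used in a similar way by Y. Li \cite{YLi}.

\begin{lem}\label{lem: savin}
Let $B'\Subset B\Subset\mathbb C^n$, and let $u$ be a smooth strictly plurisubharmonic solution of $\det(u_{j\bar l})=e^u$ near $\overline B$. If $u'$ is another such solution on $B$ and $\sup_B|u'-u|$ is small enough, then for every $m$
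$$\|u'-u\|_{C^m(B')}\leq C_m\sup_B|u'-u|.$$
\end{lem}

The second is a form of Ko\l odziej's stability theorem; see \cite[Theorem A]{GLZ}.

\begin{lem}\label{lem: stability}
Let $\theta$ be a K\"ahler form and $\mu$ a smooth volume form on $Y$. For $j\geq0$, let $u_j$ be bounded $\theta$-plurisubharmonic solutions of $(\theta+\ddb u_j)^n=e^{u_j}f_j\mu$. If $f_j\to f_0$ in $L^p$ for some $p>1$, then $u_j\to u_0$ uniformly.
\end{lem}

\subsection{Minimal Lagrangians}
For an $(n,0)$-form $\Theta$, put $\mu_\Theta=2^{-n}i^{n^2}\Theta\wedge\overline\Theta$. On a K\"ahler manifold with volume form $\nu$ we set $|\Theta|^2=\mu_\Theta/\nu$. Let $e_1,\dots,e_n$ be an orthonormal basis of a real $n$-plane $\Pi$. Its Hermitian Gram matrix is $I\pm i\omega|_\Pi$, so
\begin{equation}\label{eq: comass}
|\Theta(e_1,\dots,e_n)|^2=|\Theta|^2\det(I+i\omega|_\Pi)\leq|\Theta|^2\left(1-\tfrac1n\big|\omega|_\Pi\big|^2\right).
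\end{equation}

Let $N$ be a closed embedded minimal Lagrangian for a K\"ahler metric with ${\rm Ric}=-g$. We use two facts from \cite{Oh}. First, the Jacobi operator of $N$ is $\Box+1$, where $\Box\geq0$ is the Hodge Laplacian and normal fields are identified with $1$-forms. Second, the unit section of $K|_N$ that restricts to $\vol_N$ is parallel. The next lemma is Goldstein's local calibration \cite{Gol}.

\begin{lem}\label{lem: local}
The form $\vol_N$ extends to a holomorphic $n$-form $\Omega_N$ near $N$, defined up to sign if $N$ is not oriented. It satisfies
$$|\Omega_N|=1-\tfrac12d_N^2+O(d_N^3).$$
\end{lem}
\begin{proof}
The metric and $N$ are real analytic by elliptic regularity, so the extension exists. Since $\Omega_N$ is holomorphic and parallel along $TN$, we have $\nabla\Omega_N=0$ at points of $N$. Thus $\psi=-\log|\Omega_N|$ and $d\psi$ vanish on $N$, and $TN$ lies in the kernel of $\nabla^2\psi$. The Einstein equation reads $\ddb\psi=\omega/2$. It gives $\nabla^2\psi(Jv,Jv)=|v|^2$ for $v\in TN$.
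\end{proof}

The following is the case $H=0$, $\lambda=-1$ of \cite[Proposition 3.1]{CJL}; compare \cite[Theorem 5.2]{LP}.

\begin{lem}\label{lem: lagrangian}
Let $N$ be a closed, minimal, totally real $n$-dimensional submanifold for a K\"ahler metric with ${\rm Ric}=-g$, and let $A$ be its second fundamental form. If $\sup_N|\omega|_N|$ is small enough in terms of an upper bound for $\sup_N|A|$, then $N$ is Lagrangian.
\end{lem}

\subsection{Peak frames}
Let $L\subset Y$ be closed, real analytic and totally real of dimension $n$. Near $L$ there is a unique antiholomorphic involution $\tau$ with fixed set $L$.

\begin{defn}
A peak frame for $L$ consists of a line bundle $P$ on $Y$, a Hermitian metric $h$ on $P$ of positive curvature, and a holomorphic section $e$ of $P$ near $L$, such that $\varphi=-\log|e|_h$ and $d\varphi$ vanish on $L$. The frame is symmetric if $\varphi$ is real analytic and $\tau$-invariant near $L$.
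\end{defn}

The function $\varphi$ is strictly plurisubharmonic, and $TL$ lies in the kernel of its Hessian. Hence $\varphi$ is comparable to $d_L^2$ near $L$, and the curvature form of $h$ vanishes on $L$. We write $U_a=\{\varphi<a\}$ for the corresponding tubes. Fix $a_0>0$ so small that $\overline U_{a_0}$ is compact and $d\varphi\neq0$ on $\overline U_{a_0}\setminus L$. For a symmetric frame we also require that $\tau$ preserve $U_{a_0}$ and $\varphi$.

\begin{lem}\label{lem: frame}
Let $L$ be a Hodge Lagrangian. Every real analytic submanifold $L'$ sufficiently $C^\infty$ close to $L$ has a symmetric peak frame. This includes $L$ itself when it is real analytic.
\end{lem}
\begin{proof}
After rescaling, the Hodge form $\omega$ is the curvature of a Hermitian line bundle $P_0$, which is flat on $L$. Flat unitary line bundles on $L$ form a compact Lie group. So, given $\epsilon>0$, some power $(P,h)=P_0^q$ has a unit section over $L$ whose connection form has $C^2$ norm less than $\epsilon$.

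Transport this section to $L'$ and approximate it by a real analytic section $e$. If $L'$ is close enough to $L$, then $\log|e|$ and $\nabla e/e$ have $C^2(L')$ norm less than $2\epsilon$. Extend $e$ holomorphically and put $\varphi=-\log|e|_h$. For $v\in TL'$ we have
$$d\varphi(v)=-{\rm Re}(\nabla_ve/e),\qquad d\varphi(Jv)={\rm Im}(\nabla_ve/e).$$
Hence there is $\psi\in C^\infty(Y)$ with the same $1$-jet as $\varphi$ along $L'$ and $\|\psi\|_{C^2}\leq C\epsilon$. Here $C$ depends only on $L$ and $\omega$. For small $\epsilon$ the metric $he^{2\psi}$ has curvature $q\omega-2\ddb\psi>0$, and it makes $e$ a peak frame.

Now let $\varphi$ denote the function of this frame. Choose a real analytic metric $g_0$ on $L'$ close to the quadratic form $v\mapsto\frac12\nabla^2\varphi(Jv,Jv)$. Complexified geodesics $v\mapsto\exp(iv)$ identify a neighborhood of the zero section of $TL'$ with a neighborhood of $L'$. Under this identification $\tau$ is $v\mapsto-v$, so $\rho=|v|^2_{g_0}$ is real analytic and $\tau$-invariant. Cut off $\rho-\varphi$ at a small distance from $L'$. The result is small in $C^2$, since $\rho$ and $\varphi$ have the same $1$-jet and nearly the same Hessian along $L'$. We may therefore change the metric, keeping its curvature positive, so that $\varphi=\rho$ near $L'$.
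\end{proof}

\begin{lem}\label{lem: sections}
Fix a peak frame and $0<a<b<a_0$. Let $E$ be a Hermitian holomorphic line bundle on $Y$, and $f$ a holomorphic section of $E$ near $\overline U_{a_0}$. For large $k$ there are $s_k\in H^0(Y,E\otimes P^k)$ with
\begin{align}
|s_k/e^k-f|&\leq Ck^ne^{-k(b-a)}&&\text{on }\overline U_a,\label{eq: near}\\
|s_k|&\leq Ck^n\exp(-k\min\{\varphi,b\})&&\text{on }Y.\label{eq: far}
\end{align}
Here $\min\{\varphi,b\}$ means $b$ outside $U_b$. Moreover, for each $p\notin\overline U_a$ and all large $k$, some section of $P^k$ vanishes at $p$ and has no zero on $\overline U_a$.
\end{lem}
\begin{proof}
Let $\chi$ be a cutoff supported in $U_{a_0}$ and equal to $1$ on $U_b$. H\"ormander's estimate solves $\bar\partial v=\bar\partial\chi\cdot fe^k$ with $\|v\|_{L^2}\leq C\exp(-kb)$. Put $s_k=\chi fe^k-v$. On a ball of radius $1/k$ the weight $h^k$ varies by a bounded factor in a local frame. So a holomorphic section is bounded at the center by $Ck^n$ times its $L^2$ norm on the ball. Applying this to $v$ on $U_b$, and to $s_k$ on $Y$, gives \eqref{eq: near} and \eqref{eq: far}.

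For the last statement choose $b$ with $p\notin U_b$, and take $E$ trivial and $f=1$. The Bergman kernel asymptotics \cite{Tian} provide $\sigma_k\in H^0(P^k)$ with $|\sigma_k(p)|=1$ and $\sup_Y|\sigma_k|\leq C$. The section
$$s_k-\frac{s_k(p)}{\sigma_k(p)}\,\sigma_k$$
vanishes at $p$. By \eqref{eq: near} and \eqref{eq: far}, its quotient by $e^k$ tends to $1$ uniformly on $\overline U_a$.
\end{proof}

\section{Lower bounds for the volume form}\label{sec: lower}

Fix a peak frame, a level $a\in(0,a_0)$ and a smooth volume form $\mu$ on $Y$. Put $W=U_a$. The aim of this section is to make the Einstein volume form of a double cover as large as we like away from $W$.

\begin{prop}\label{prop: wall}
Let $Q\subset Y\setminus\overline W$ be compact and let $M>0$. For every large $k$ there is $s\in H^0(Y,P^{2k})$ with smooth divisor such that:
\begin{itemize}
\item[(a)] $s$ has a nowhere vanishing square root on $\overline W$;
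\item[(b)] the double cover $\pi:X\to Y$ defined by $s$ has ample canonical bundle, and its Einstein volume form satisfies $\nu\geq M\pi^*\mu$ on $\pi^{-1}(Q)$.
\end{itemize}
\end{prop}

\begin{proof}
We first treat one point of $Q$, then combine finitely many points using a reducible divisor, and finally smooth that divisor.

\emph{Step 1: one point.} Let $d=2n+4$ and let $\Phi\subset\mathbb P^n$ be the Fermat hypersurface $\sum_jZ_j^d=0$. The double cover $Z\to\mathbb P^n$ branched along $\Phi$ has as canonical bundle the pullback of $\mathcal O(1)$. Its Einstein volume form is invariant under the covering involution. It therefore descends to a smooth volume form $\beta$ on $\mathbb P^n\setminus\Phi$.

Let $p\in Q$. By Lemma~\ref{lem: sections}, there are $l$ with $P^l$ very ample and $\sigma_1\in H^0(P^l)$ which vanishes at $p$ and has no zero on $\overline W$. After a small perturbation we may assume $d\sigma_1(p)\neq0$. Choose general sections $\sigma_2,\dots,\sigma_n$ vanishing at $p$, and a general section $\sigma_0$. Then the $\sigma_j$ have no common zero, and $z_j=\sigma_j/\sigma_0$, $1\leq j\leq n$, are coordinates centered at $p$. Multiplying the $\sigma_j$ with $j\neq1$ by a small constant, we arrange
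\begin{equation}\label{eq: dominant}
\sum_{j\neq1}|\sigma_j|^d\leq\tfrac12|\sigma_1|^d\quad\text{on }\overline W.
\end{equation}

For $0<\epsilon\leq1$ consider the morphism
$$F_p=[\epsilon\sigma_0:\sigma_1:\dots:\sigma_n]:Y\to\mathbb P^n.$$
It sends $p$ to $[1:0:\dots:0]\notin\Phi$, and near $p$ it is the map $z\mapsto z/\epsilon$. Thus $F_p^*\beta/\mu$ at $p$ is a positive constant times $\epsilon^{-2n}$. Fix $\epsilon$ so small that, on a compact neighborhood $V_p$ of $p$, the map $F_p$ avoids $\Phi$ and
\begin{equation}\label{eq: onepoint}
F_p^*\beta>2M\mu.
\end{equation}

Let $s_p\in H^0(P^{ld})$ be the pullback of the Fermat polynomial. By \eqref{eq: dominant}, we have $s_p=\sigma_1^d(1+w)$ on $\overline W$ with $|w|\leq\frac12$. So $s_p$ has a nowhere vanishing square root there. This property and \eqref{eq: onepoint} persist if $F_p$ is composed with a projective transformation near the identity.

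\emph{Step 2: a normal crossing divisor.} Cover $Q$ by finitely many $V_{p_1},\dots,V_{p_N}$, with maps $F_i$ and sections $s_i\in H^0(P^{2k_i})$. Compose the $F_i$ in turn with general projective transformations near the identity. By Kleiman's theorem \cite{Kl}, the divisors $D_i=\{s_i=0\}$ are then smooth and have simple normal crossings.

For large $k$ put $k_0=k-\sum_{i\geq1}k_i$. By \eqref{eq: near} and Bertini's theorem, there is $s_0\in H^0(P^{2k_0})$ with $s_0/e^{2k_0}$ close to $1$ on $\overline W$, whose divisor $D_0$ is smooth and keeps the crossings normal. Then $s'=s_0s_1\cdots s_N\in H^0(P^{2k})$ satisfies (a).

Let $X'\to Y$ be the fiber product of the $N+1$ double covers $w_i^2=s_i$. It is smooth, and its canonical bundle is the pullback of $K_Y\otimes P^k$, which is ample for large $k$. Its Einstein volume form is invariant under the Galois group, and descends to a volume form $\nu'$ on $\{s'\neq0\}$. Each $F_i$ lifts to a holomorphic map $X'\to Z$. Lemma~\ref{lem: comparison} on the closed manifold $X'$ gives $\nu'\geq F_i^*\beta$. By \eqref{eq: onepoint},
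\begin{equation}\label{eq: snc}
\nu'\geq2M\mu\quad\text{on }Q\cap\{s'\neq0\}.
\end{equation}

\emph{Step 3: smoothing.} Let $\theta$ be the sum of $\kappa(\mu)$ and the curvature form of $h^k$. It is K\"ahler for large $k$. The form $\mu/|s'|$ pulls back to a smooth positive volume form on $X'$, because $z=w^2$ gives $|dz|^2/|z|=4|dw|^2$. Hence $\nu'=e^{u'}\mu/|s'|$ for a continuous function $u'$ on $Y$. This function is $\theta$-plurisubharmonic off the divisor, and so on all of $Y$. Its Monge-Amp\`ere measure does not charge the divisor, since $u'$ is bounded. Therefore
\begin{equation}\label{eq: MA}
\frac1{n!}(\theta+\ddb u')^n=\frac{e^{u'}\mu}{|s'|}\quad\text{on }Y.
\end{equation}
In the same way, if $s\in H^0(P^{2k})$ has smooth divisor, the Einstein volume form of its double cover is $e^{u_s}\mu/|s|$. Here $u_s$ is continuous and solves \eqref{eq: MA} with $s$ in place of $s'$.

Choose $s''$ with smooth divisor. Then $s'+\lambda s''$ has smooth divisor for all but finitely many $\lambda\in\mathbb C$. Fix $1<p<q<2$. The average of $|1+\lambda w|^{-q}$ over $|\lambda|<r$ is bounded independently of $r>0$ and $w\in\mathbb C$. So the average over $|\lambda|<r$ of $\int_Y|s'+\lambda s''|^{-q}\mu$ is at most $C\int_Y|s'|^{-q}\mu$. This is finite because the crossings are normal.

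We can thus find $\lambda_j\to0$ such that $s^{(j)}=s'+\lambda_js''$ has smooth divisor and $|s^{(j)}|^{-1}$ is bounded in $L^q$. By Vitali's theorem, $|s^{(j)}|^{-1}\to|s'|^{-1}$ in $L^p$. Lemma~\ref{lem: stability} then gives $u_{s^{(j)}}\to u'$ uniformly.

By \eqref{eq: snc} and continuity, on $Q$ we have
$$e^{u'}-M|s'|\geq\tfrac12e^{u'}\geq c>0.$$
Hence $e^{u_s}\geq M|s|$ on $Q$ for $s=s^{(j)}$ with $j$ large, which is (b). Property (a) persists under a small perturbation of $s'$.
\end{proof}

\section{Convergence}\label{sec: convergence}

Let $L$ be a real analytic Hodge Lagrangian with a symmetric peak frame. Fix $a\in(0,a_0)$ and put $W=U_a$. Constants in this section may depend on $a$.

\subsection{The Cheng-Yau metric}
Choosing first $C$ large and then $c$ small, we obtain a subsolution $\nu_0=ce^{C\varphi}\mu$ on $\overline U_{a_0}$. For $b\in[a,a_0]$ define
$$\beta_b=(b-\varphi)^{-(n+1)}\nu_0\quad\text{on }U_b.$$
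Put $\gamma=\ddb\varphi$ and $|\partial\varphi|^2={\rm tr}_\gamma(i\partial\varphi\wedge\bar\partial\varphi)$. Then
$$
\kappa(\beta_b)\geq\frac{\gamma}{b-\varphi}+\frac{i\partial\varphi\wedge\bar\partial\varphi}{(b-\varphi)^2},
\qquad\text{so}\qquad
\kappa(\beta_b)^n\geq\frac{b-\varphi+|\partial\varphi|^2}{(b-\varphi)^{n+1}}\,\gamma^n.
$$
The last numerator has a positive lower bound, since $d\varphi\neq0$ off $L$. Hence there is $c_0>0$ such that $c_0\beta_b$ is a subsolution for all $b\in[a,a_0]$.

The domain $W$ is strongly pseudoconvex, with strictly plurisubharmonic defining function $\varphi-a$. By Cheng-Yau \cite[Section 4]{CY1}, it has a unique complete K\"ahler metric $g_W$ with ${\rm Ric}=-g_W$, and the volume form of this metric satisfies
\begin{equation}\label{eq: CY}
C^{-1}\beta_a\leq\nu_W\leq C\beta_a.
\end{equation}
By uniqueness, $\tau$ is an antiholomorphic isometry of $g_W$. Its fixed set $L$ is therefore totally geodesic and Lagrangian.

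\subsection{Convergence of the metrics}
For small $\eta>0$, apply Proposition~\ref{prop: wall} with $Q=Y\setminus U_{a+\eta}$ and $M=\eta^{-n-2}$. Let $\eta=\eta_k$ tend to zero slowly enough as $k\to\infty$. We obtain, for every large $k$, a double cover $\pi_k:X_k\to Y$ which is trivial over a neighborhood of $\overline W$. Its Einstein volume form satisfies
\begin{equation}\label{eq: outside}
\nu_k\geq\eta_k^{-n-2}\,\pi_k^*\mu\quad\text{over }Y\setminus U_{a+\eta_k}.
\end{equation}
The covering involution is an isometry, so both sheets induce the same metric $g_k$ on $W$.

\begin{prop}\label{prop: metrics}
We have $g_k\to g_W$ in $C^\infty_{loc}(W)$. Moreover, for large $k$,
\begin{equation}\label{eq: inside}
\nu_k\geq c_0\,\pi_k^*\beta_{a+2\eta_k}\quad\text{over }\overline U_{a+\eta_k}.
\end{equation}
\end{prop}
\begin{proof}
Write $\eta=\eta_k$. On $\partial U_{a+\eta}$ we have $\beta_{a+2\eta}=\eta^{-n-1}\nu_0$. So \eqref{eq: outside} gives \eqref{eq: inside} over this hypersurface when $k$ is large. Lemma~\ref{lem: comparison}, applied to $\pi_k$ on the compact set $\pi_k^{-1}(\overline U_{a+\eta})$, proves \eqref{eq: inside}.

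The form $\nu_k$ is smooth on $\overline W$, while $\nu_W$ blows up at $\partial W$. So Lemma~\ref{lem: comparison} gives $\nu_k\leq\nu_W$ on $W$.

For the opposite bound, fix $\epsilon\in(0,1)$ and consider the subsolution $\nu_W^{1-\epsilon}\nu_0^\epsilon$. On $\partial U_{a-\eta}$, the estimates \eqref{eq: CY} and \eqref{eq: inside} give
$$
\nu_W^{1-\epsilon}\nu_0^\epsilon\leq C\eta^{-(1-\epsilon)(n+1)}\nu_0,\qquad
\nu_k\geq c_0(3\eta)^{-(n+1)}\nu_0.
$$
For large $k$ the second bound exceeds the first. One more application of Lemma~\ref{lem: comparison} yields
$$(\nu_0/\nu_W)^\epsilon\leq\nu_k/\nu_W\leq1\quad\text{on }U_{a-\eta_k}.$$
Since $\epsilon$ is arbitrary, $\nu_k/\nu_W\to1$ locally uniformly on $W$. Lemma~\ref{lem: savin} improves this to smooth convergence.
\end{proof}

\subsection{Convergence of the flow}
By Proposition~\ref{prop: metrics}, the mean curvature of $L$ and the restriction of the K\"ahler form to $L$ tend to zero, while the surrounding geometry converges. This is the setting of \cite[Theorem 1.1]{CJL}. We also need to locate the limit of the flow, so we give the short direct argument.

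\begin{proof}[Proof of Theorem~\ref{thm: main}]
Using the normal exponential map of $g_W$, write submanifolds near $L$ as graphs of sections $v$ of the normal bundle. Up to reparametrization, the mean curvature flow of a graph for a metric $g$ is a quasilinear parabolic system $\partial_tv=\mathcal M(g,v)$. We have
$$\mathcal M(g_W,0)=0,\qquad D_v\mathcal M(g_W,0)=-\mathcal L,\qquad\mathcal L=\Box+1.$$
The operator $\mathcal L$ is invertible. By the implicit function theorem and Proposition~\ref{prop: metrics}, there are $v_k\to0$ in $C^\infty$ with $\mathcal M(g_k,v_k)=0$.

Let $L_k$ be the graph of $v_k$. It is embedded, minimal and totally real. Its second fundamental form and the restriction to it of the K\"ahler form tend to zero. By Lemma~\ref{lem: lagrangian}, $L_k$ is Lagrangian for large $k$. This proves (ii).

For (i), put $w=v-v_k$. The flow starting at $L$ becomes
$$\partial_tw+\mathcal Lw=R_k(w),\qquad w(0)=-v_k,$$
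where $R_k(w)=\mathcal M(g_k,v_k+w)+\mathcal Lw$. Let $\mathcal X^j$ be the space of sections $w$ over $L\times[0,\infty)$ for which $e^{t/2}w$ is bounded in the parabolic H\"older space $C^{j+\alpha}$. Since $\mathcal L\geq1$, the Schauder estimates show that
$$w\mapsto(\partial_tw+\mathcal Lw,\ w(0))$$
is an isomorphism from $\mathcal X^2$ to $\mathcal X^0\times C^{2+\alpha}(L)$.

We have $R_k(0)=0$. The Lipschitz constant of $R_k:\mathcal X^2\to\mathcal X^0$ on the ball of radius $r$ is at most $Cr+o(1)$ as $k\to\infty$. Fix $r$ small. For large $k$, the contraction principle gives a solution $w\in\mathcal X^2$. Parabolic regularity gives exponential decay of all its derivatives. Thus the flow exists for all time and converges exponentially to $L_k$.
\end{proof}

\section{Thin tubes and calibrations}\label{sec: thin}

We now assume that $L$ is oriented and take $a$ small. Constants in this section, including those in $O(\cdot)$, are independent of $a$ and $k$ unless stated otherwise.

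\subsection{The flat model}
By \cite{CY2}, the equation $\det D^2v=2^ne^v$ has a unique smooth convex solution on the unit ball of $\mathbb R^n$ that tends to $+\infty$ at the boundary. It is radial, so $v(y)=f(|y|^2)$ with $f$ smooth on $[0,1)$ and
\begin{equation}\label{eq: ODE}
(f')^{n-1}(f'+2xf'')=e^f.
\end{equation}
Integrating gives
$$f'(x)^n=\frac n2\int_0^1r^{n/2-1}e^{f(rx)}\,dr,$$
so $f'>0$ and $f''\geq0$.

On the tube $\{\zeta\in\mathbb C^n:|{\rm Im}\,\zeta|<1\}$, the volume form $e^{f(|{\rm Im}\,\zeta|^2)}\mu_{d\zeta}$ defines a K\"ahler-Einstein metric $g_{\rm flat}$. The form $\Omega_{\rm flat}=e^{f(0)/2}d\zeta_1\wedge\dots\wedge d\zeta_n$ restricts to the volume form of $\mathbb R^n$, and
\begin{equation}\label{eq: flatnorm}
|\Omega_{\rm flat}|^2=\exp\big(f(0)-f(|{\rm Im}\,\zeta|^2)\big).
\end{equation}

Let $g_0$ be the real analytic metric induced on $L$ by $\gamma=\ddb\varphi$. Shrinking $a_0$, we extend $\vol_{g_0}$ to a nowhere vanishing holomorphic form $\Omega_*$ near $\overline U_{a_0}$. Define
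$$m_a=a^{-n}e^{f(\varphi/a)}\mu_{\Omega_*}\quad\text{on }U_a.$$

\begin{lem}\label{lem: thin}
For small $a$ we have $e^{-Ca}m_a\leq\nu_W\leq e^{Ca}m_a$ on $W=U_a$.
\end{lem}
\begin{proof}
Work in complexified coordinates $z=x+iy$ of $L$. A $\tau$-invariant function is even in $y$, so $\varphi=(g_0)_{jl}(x)y_jy_l+O(|y|^4)$. For the same reason,
$$\gamma^n/n!=(1+O(\varphi))\mu_{\Omega_*},\qquad|\partial\varphi|^2=2\varphi\,(1+O(\varphi)).$$
We have $\kappa(m_b)=\ddb f(\varphi/b)>0$. With $f'$ and $f''$ evaluated at $\varphi/b$,
$$
\frac{\kappa(m_b)^n}{n!}=b^{-n}(f')^{n-1}\left(f'+f''\,\frac{|\partial\varphi|^2}{b}\right)\frac{\gamma^n}{n!}=e^{O(b)}m_b.
$$
The last step uses \eqref{eq: ODE} and the signs of $f'$ and $f''$. Thus $e^{-Cb}m_b$ is a subsolution and $e^{Cb}m_b$ is a supersolution on $U_b$.

For $b>a$, the ratio $m_b/\nu_W$ tends to zero at $\partial W$. For $b<a$, the ratio $\nu_W/m_b$ tends to zero at $\partial U_b$. Apply Lemma~\ref{lem: comparison} in both cases and let $b\to a$.
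\end{proof}

A \emph{scaled chart} is a coordinate system $\zeta=z/\sqrt a$, where $z$ complexifies $g_0$-normal coordinates at a point of $L$. On bounded sets in a scaled chart we have, with all derivatives,
$$\varphi/a=|{\rm Im}\,\zeta|^2+O(a),\qquad a^{-n/2}\Omega_*=(1+O(a))\,d\zeta_1\wedge\dots\wedge d\zeta_n.$$
Lemmas~\ref{lem: thin} and~\ref{lem: savin} therefore give, for every $m$,
\begin{equation}\label{eq: chart}
\|g_W-g_{\rm flat}\|_{C^m}\leq C_ma\quad\text{on }\{|{\rm Re}\,\zeta|<1,\ |{\rm Im}\,\zeta|^2<\tfrac23\}.
\end{equation}

\subsection{The calibration}

\begin{proof}[Proof of Theorem~\ref{thm: calibrated}]
Fix a small $a<a_0/4$.

\emph{Step 1: a global holomorphic form.} Apply Lemma~\ref{lem: sections} twice, with $E$ trivial and with $E=K_Y$. For large $l$ we get $s\in H^0(P^{2l})$ and $\sigma\in H^0(K_Y\otimes P^l)$ such that $s/e^{2l}$ is close to $1$, and $\sigma/e^l$ is close to $\Omega_*$, on $\overline U_{a_0/2}$. By Bertini's theorem we may assume that $s$ has smooth divisor.

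Let $\pi:Y_0\to Y$ be the double cover $w^2=s$. Then $\Theta_0=\sigma/w$ is a holomorphic $n$-form on $Y_0$. Identify $\overline U_{a_0/2}$ with the sheet on which $w/e^l$ is close to $1$, and let $L_0$ be the copy of $L$ in this sheet. Taking $l$ large, we arrange that
$$|\Theta_0/\Omega_*-1|\leq a\quad\text{on }\overline U_{a_0/2}.$$

The bundle $\pi^*P$ is ample, so it has a positively curved metric $\pi^*h\cdot e^{-\psi}$. Let $\chi$ be a cutoff which equals $1$ near $\overline U_{a_0/2}$ and vanishes near the ramification locus. For small $\epsilon$, the metric $\pi^*h\cdot e^{-\epsilon(1-\chi)\psi}$ has positive curvature. Indeed, off the support of $\chi$ its curvature is a convex combination of a semipositive and a positive form. On the support of $\chi$ the curvature of $\pi^*h$ is already positive.

Thus $L_0\subset Y_0$ has a symmetric peak frame with the same function $\varphi$. Apply Section~\ref{sec: convergence} to it, with the same tube $W=U_a$. We obtain double covers $X_k\to Y_0$ and minimal Lagrangians $L_k$. Let $\Theta$ be the pullback to $X_k$ of $a^{-n/2}e^{f(0)/2}\Theta_0$.

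\emph{Step 2: the size of $\Theta$.} We claim that for large $k$,
\begin{equation}\label{eq: small}
|\Theta|\leq1-c\quad\text{over }Y_0\setminus U_{a/4}.
\end{equation}
By \eqref{eq: outside} and \eqref{eq: inside}, there is $\delta>0$, depending on $a$ and $\Theta_0$, such that $|\Theta|\leq\frac12$ over $Y_0\setminus U_{a-\delta}$ for large $k$. On the compact set $\overline U_{a-\delta}\setminus U_{a/4}$, Proposition~\ref{prop: metrics} and Lemma~\ref{lem: thin} give
$$|\Theta|^2\leq(1+O(a))\,e^{f(0)-f(1/4)}$$
for large $k$. This proves the claim when $a$ is small.

Now take $k$ large in terms of $a$. By \eqref{eq: chart} and Theorem~\ref{thm: main}(ii), in every scaled chart the triple $(g_k,L_k,\Theta)$ is within $O(a)$ of $(g_{\rm flat},\mathbb R^n,\Omega_{\rm flat})$ in $C^{10}$. Multiply $\Theta$ by a complex constant $1+O(a)$ so that
$$\alpha=\Theta|_{L_k}-\vol_{L_k}$$
has integral zero. The form $\alpha$ is $O(a)$ in $C^9$ in scaled charts, and \eqref{eq: small} still holds.

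\emph{Step 3: correction by an exact form.} Identify $L_k$ with $L$ as a graph. Let $\xi=d^*G\alpha$, where $d^*$ and the Green operator $G$ are those of the fixed metric $g_0$. Then $d\xi=\alpha$, $d^*\xi=0$ and $\sup|\xi|_{g_0}\leq C\sup|\alpha|_{g_0}$. Since $\xi$ has degree one less than $\alpha$, in the scaled metric $a^{-1}g_0$ this reads
$$\sup|\xi|\leq Ca^{-1/2}\sup|\alpha|\leq C\sqrt a.$$
By interior elliptic estimates, $\xi$ is $O(\sqrt a)$ in $C^8$ in scaled charts.

Write $d_k$ for the $g_k$-distance to $L_k$. Extend $\xi$ to an $(n-1,0)$-form $\tilde\xi$ on $U_{a/2}$ which is $O(\sqrt a)$ in $C^4$, and such that $\bar\partial\tilde\xi$ vanishes on $L_k$ together with its first two derivatives. To do so, take locally the third order Taylor polynomial of the formal holomorphic extension. These local forms agree up to $O(d_k^4)$, so they can be patched by a partition of unity.

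Let $\chi_1$ be a fixed cutoff function of $\varphi/a$, equal to $1$ on $U_{a/4}$ and supported in $U_{a/2}$. Define
$$\Psi=\Theta-d(\chi_1\tilde\xi)$$
on both sheets over $W$, and $\Psi=\Theta$ elsewhere. This is a smooth closed form on $X_k$, and $\Psi|_{L_k}=\vol_{L_k}$. It remains to show that $|\Psi(\Pi)|\leq1$ for every unit $n$-plane $\Pi$.

Near $L_k$ we have $\Psi=\Theta'-\bar\partial\tilde\xi$, where $\Theta'=\Theta-\partial\tilde\xi$ has type $(n,0)$. The form $\Theta'$ restricts to $\vol_{L_k}$, and $\bar\partial\Theta'=O(d_k^2)$. It therefore has the same $2$-jet along $L_k$ as the form $\Omega_{L_k}$ of Lemma~\ref{lem: local}. All the data are uniformly bounded in scaled charts, so Taylor's theorem and \eqref{eq: comass} give
$$|\Psi(\Pi)|\leq1-\tfrac12d_k^2+Cd_k^3.$$
This is at most $1$ for $d_k\leq r_1$, with $r_1>0$ independent of $a$ and $k$.

On $U_{a/2}\cap\{d_k\geq r_1\}$, formula \eqref{eq: flatnorm} gives
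$$|\Psi(\Pi)|\leq1-c(r_1)+O(\sqrt a),$$
which is less than $1$ if $a$ was chosen small enough. The second sheet is isometric to the first, and everywhere else \eqref{eq: small} applies. Hence ${\rm Re}\,\Psi$ is a calibration on $X_k$, and it calibrates $L_k$.
\end{proof}

\section{Minimization in a fixed manifold}\label{sec: fixed}

In this last section the K\"ahler-Einstein manifold $X$ is given. The form of Lemma~\ref{lem: local} supplies a peak frame for the Einstein metric itself.

\begin{proof}[Proof of Theorem~\ref{thm: divisor}]
Write $\Omega=\Omega_L$, a holomorphic form near $L$ twisted by the orientation bundle. By Lemma~\ref{lem: local}, $e=\Omega^2$ is a peak frame for $P=K_X^2$ with its Einstein Hermitian metric. Fix $0<a<b<a_0$, and $r>0$ so small that $T=\{d_L<r\}$ is a tubular neighborhood with closure in $U_a$.

Lemma~\ref{lem: sections} with $f=1$ gives $s_k\in H^0(K_X^{2k})$. After an arbitrarily small perturbation we may assume that the divisor $D$ of $s_k$ is smooth. On $U_a$ write
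$$s_k=\Omega^{2k}(1+w_k)^{2k},$$
with $w_k$ holomorphic and tending uniformly to zero. Divide $s_k$ by the $2k$-th power of the mean of $1+w_k$ over $L$. We may then assume that $\int_Lw_k\vol_L=0$.

The twisted form $w_k\Omega$ is closed on $T$ and has integral zero over $L$, so it is exact. Using the radial homotopy operator of $T$ and the Green operator of $L$, we get $w_k\Omega=d\xi_k$ with $\sup_T|\xi_k|\to0$.

Consider the unramified cover
$$\widehat X=\{\alpha\in K_X|_{X\setminus D}:\alpha^{2k}=s_k\}\longrightarrow X\setminus D,$$
with the pulled back metric. It carries a tautological holomorphic $n$-form $\Theta$, and $|\Theta|=|s_k|^{1/2k}$. Over $T$ we have locally $\Theta=\zeta(1+w_k)\Omega$ with $\zeta^{2k}=1$. The pair $(\zeta,\Omega)$ is determined up to a common sign, so $\zeta\xi_k$ is a well defined form on the cover of $T$.

Let $\chi$ be a cutoff supported in $T$ and equal to $1$ on $\{d_L\leq r/2\}$. Define the closed form
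$$\Psi=\Theta-d(\chi\,\zeta\xi_k)\quad\text{on }\widehat X.$$
Let $\Pi$ be a unit $n$-plane. There are three regions to consider.
\begin{itemize}
\item Over $\{d_L\leq r/2\}$ we have $\Psi=\zeta\Omega$, and $|\Omega|\leq1-cd_L^2$.
\item Over the rest of $T$ we have $|\Psi(\Pi)|\leq|\Omega|+o(1)\leq1-c$ for large $k$.
\item Outside $T$, estimate \eqref{eq: far} gives $|\Psi|\leq(1+o(1))e^{-\min\{\varphi,b\}/2}\leq1-c$ for large $k$.
\end{itemize}
Since $X$ is compact, these bounds and \eqref{eq: comass} show that, on all of $\widehat X$,
\begin{equation}\label{eq: global}
|\Psi(\Pi)|\leq1-c\left(d_L^2+\big|\omega|_\Pi\big|^2\right).
\end{equation}

Let $\widehat L$ be the orientation double cover of $L$. The form $(1+w_k)\Omega$ defines a lift $\widehat L\to\widehat X$ of the inclusion, along which $\Psi$ is the volume form. Lift the homotopy from the inclusion to $F$, and call its end $\widehat F$. By Stokes' theorem and \eqref{eq: global},
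$$
2\Vol(L)=\int_{\widehat L}\widehat F^*{\rm Re}\,\Psi\leq2\int_L\Big(1-c\big(d_L(F)^2+|F^*\omega|^2\big)\Big)\vol_F.
$$
This is the stated inequality. If $\Vol(F)=\Vol(L)$, then $F$ maps into $L$. It is then a covering of $L$ with one sheet, hence a diffeomorphism.
\end{proof}

\begin{rk}\label{rk: example}
The divisor in Theorem~\ref{thm: divisor} cannot be omitted. Goldstein \cite{Gol} gave an immersed null-homotopic example, and expressed the hope that embedded minimal Lagrangians would be globally minimizing. For homotopy classes this fails.

Let $Y=\mathbb P^1\times\mathbb P^1$. Let $s$ be a small real perturbation of $(x_0^2+x_1^2)^3(y_0^2+y_1^2)^3$ with smooth divisor. The double cover $X=\{w^2=s\}$ has as canonical bundle the pullback of $\mathcal O(1,1)$, and it is simply connected by \cite{Cor}. Since $s>0$ on $\mathbb{RP}^1\times\mathbb{RP}^1$, the real locus $L$ of $X$ is the full preimage of this torus. It is connected, because the real line bundle $\mathcal O(3,3)$ is nontrivial on the torus.

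Thus $L$ is an embedded, totally geodesic Lagrangian torus. It is null-homologous, being the preimage of a boundary. As $X$ is simply connected, the Hurewicz theorem shows that $L$ is null-homotopic.
\end{rk}

\end{document}
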